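\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{nonumtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\sgnrk}{sgnrk}
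\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Totally real fields with units of every signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at least one eighth of totally real cubic fields, ordered by discriminant, have units of every signature. We also prove that for every odd $n\ge 3$ there are infinitely many totally real $S_n$-fields whose narrow class number is odd. Both statements are predicted by the heuristics of Dummit and Voight, and neither follows from the average size of the $2$-torsion in the narrow class group. The first is proved by showing that a quadratic symbol on the unramified $2$-Selmer group is equidistributed. The second is proved by counting symmetric matrices modulo $2$ with theta series.
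\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a totally real number field of degree $n$, with unit group $E_K$, class group $C_K$ and narrow class group $C_K^+$. The signs of the units at the real places form a subgroup of $\{\pm1\}^n$, whose rank is the \defi{signature rank} $\sgnrk(E_K)$. The field has \defi{units of every signature} if this rank is $n$, or equivalently if $C_K^+=C_K$. For $n=2$ this is the solubility of the negative Pell equation. We call $K$ an \defi{$S_n$-field} if its Galois closure has group $S_n$.

Dummit and Voight \cite{DV} conjectured the distribution of the signature rank, and of the $2$-rank of $C_K^+$, among $S_n$-fields of odd degree. They predict that about $36.3\%$ of totally real cubic fields have units of every signature. They also predict that in every odd degree a positive proportion of totally real $S_n$-fields have odd narrow class number (about $28.9\%$ when $n$ is large).

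The known results in this direction come from averages. Bhargava \cite{Bh2} and Bhargava--Varma \cite{BV} proved that $\#C_K[2]$ and $\#C_K^+[2]$ have means $5/4$ and $2$ over totally real cubic fields. It follows that at least half of these fields do \emph{not} have units of every signature. Ho, Shankar and Varma \cite{HSV} bounded the mean of $\#C_K^+[2]$ by $1+2^{-r_2}$ for fields of odd degree with $r_2$ complex places that are defined by binary forms. When $r_2\ge1$ the bound is less than $2$, and they obtain infinitely many $S_n$-fields with odd narrow class number. For totally real fields this argument gives nothing, because a mean of $2$ is compatible with $\#C_K^+[2]=2$ for every field.

This paper treats the totally real case. Our first main result is the following (Theorem \ref{thm:cubic}).

\begin{nonumtheorem}
When totally real cubic fields are ordered by discriminant, those with units of every signature have lower density at least $1/8$.
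\end{nonumtheorem}

To our knowledge no positive lower bound was known. The proof also narrows the range for the other densities that \cite{DV} predicts for units in cubic fields, as shown in Table \ref{table}.

\begin{table}[ht]
\begin{tabular}{l|ccc}
 & from \cite{Bh2,BV} & this paper & predicted in \cite{DV}\\ \hline
$\sgnrk(E_K)=3$ & $[0,\,1/2]$ & $[1/8,\,1/2]$ & $0.363$\rule{0pt}{12pt}\\
$\sgnrk(E_K)=2$ & $[1/4,\,1]$ & $[3/8,\,7/8]$ & $0.618$\\
$\sgnrk(E_K)=1$ & $[0,\,1/4]$ & $[0,\,1/8]$ & $0.019$\\
$C_K^+\to C_K$ splits & $[3/4,\,1]$ & $[7/8,\,1]$ & $0.944$
\end{tabular}
\medskip
\caption{Intervals containing the lower and upper densities among totally real cubic fields.}\label{table}
\end{table}

The idea is as follows. If $K(\sqrt a)/K$ is everywhere unramified, then $(a)=\mathfrak a^2$, and we can evaluate the character of the extension at $\mathfrak a$. If the value is $-1$, then $\mathfrak a$ is not principal, so the class of $a$ does not come from a unit. We prove that this happens half of the time (Theorem \ref{thm:equi}). The value depends on $C_K/C_K^4$, and is not seen by the $2$-torsion averages.

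Our second main result concerns all odd degrees (Theorem \ref{thm:odd}).

\begin{nonumtheorem}
For every odd $n\ge3$ there are infinitely many totally real $S_n$-fields of degree $n$ with odd narrow class number. In particular, these fields have odd class number and units of every signature.
\end{nonumtheorem}

This appears to be new for each such $n$, including $n=3$. In even degree $n\geq 4$, Siad \cite{Si} obtained infinitely many $S_n$-fields of each signature with units of every signature. Together with \cite{HSV}, the theorem therefore shows that infinitely many such fields exist in every degree $n\ge3$ and with every possible number of real places. If the condition on the Galois group is dropped, we obtain infinitely many totally real fields with odd narrow class number in every degree $n\ge2$ (Corollary \ref{cor:all}).

The proof of the second theorem uses no averages. We count self-adjoint operators with a given characteristic polynomial on positive definite unimodular lattices. An odd count forces an odd narrow class number. The counts assemble into a theta series, and we show that this series is nonzero modulo $2$ by expanding it at another cusp.

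Both theorems are unconditional. They do not give the exact densities conjectured in \cite{DV}, and the second does not give a positive proportion.

\subsection*{Organization}
Section \ref{sec:pairing} defines the self-pairing and relates it to totally positive units. Section \ref{sec:forms} computes it from a pair of ternary quadratic forms. Section \ref{sec:cubic} proves its equidistribution and the first theorem.

Sections \ref{sec:operators}--\ref{sec:odd} are independent of these. Section \ref{sec:operators} relates self-adjoint operators to the narrow class number, Section \ref{sec:theta} gives a criterion for an odd count, and Section \ref{sec:odd} proves the second theorem.

Appendix \ref{app} treats two character sums, one for each theorem. Throughout, $e(x)=e^{2\pi ix}$.

\section{The self-pairing on the unramified Selmer group}\label{sec:pairing}

Let $K$ be totally real of degree $n$, and let $E_K^+$ be its group of totally positive units. As in \cite{DV}, write $\rho$, $\rho^+$ and $\rho_\infty$ for the $2$-ranks of $C_K$, $C_K^+$ and $E_K^+/E_K^2$. Then $\sgnrk(E_K)=n-\rho_\infty$, and the kernel of $C_K^+\to C_K$ is $(\Z/2\Z)^{\rho_\infty}$. Hence $\rho^+\le\rho+\rho_\infty$, with equality if and only if $C_K^+\to C_K$ splits.

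Consider the following subgroups of $K^*/K^{*2}$:
\begin{align*}
\Sel^+(K)&=\{a:\ a\text{ is totally positive and $(a)$ is the square of an ideal}\},\\
\Sel^{\rm ur}(K)&=\{a:\ K(\sqrt a)/K\text{ is unramified at every place}\}.
\end{align*}
They have orders $2^{\rho^+}$ and $2^\rho$ respectively \cite[\S\S3--4]{DV}. Both $\Sel^{\rm ur}(K)$ and $E_K^+/E_K^2$ are subgroups of $\Sel^+(K)$.

\begin{definition}
For $a\in\Sel^{\rm ur}(K)$, let $\chi_a:C_K\to\{\pm1\}$ be the character of $K(\sqrt a)/K$, and write $(a)=\mathfrak a^2$. The \defi{self-pairing} of $a$ is
\[ \sigma(a)=\chi_a(\mathfrak a). \]
Let $N_\pm(K)$ be the number of nontrivial $a\in\Sel^{\rm ur}(K)$ with $\sigma(a)=\pm1$.
\end{definition}

Multiplying $a$ by a square does not change the class of $\mathfrak a$, so $\sigma$ is well defined.

\begin{lemma}\label{lem:units}
We have $2^{\rho_\infty}\le 2^{\rho^+}-N_-(K)$. If $N_+(K)=0$, then $\rho_\infty=\rho^+-\rho$.
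\end{lemma}

\begin{proof}
If $a\in\Sel^{\rm ur}(K)$ is represented by a unit, then $\sigma(a)=1$. So $E_K^+/E_K^2$ omits at least $N_-(K)$ elements of $\Sel^+(K)$. If $N_+(K)=0$, then $E_K^+/E_K^2$ meets $\Sel^{\rm ur}(K)$ trivially. This gives $\rho_\infty+\rho\le\rho^+$, and the reverse inequality always holds.
\end{proof}

\begin{remark}
The sign $\sigma(a)$ is an abelian arithmetic Chern--Simons invariant in the sense of \cite{CKKPPY}. Invariants of this kind enter the conjectures of Sawin and Wood \cite{SW} on unramified extensions. Using information about $4$-ranks to produce units of given signs goes back to R\'edei, and is the basis of the work of Fouvry and Kl\"uners \cite{FK} on the negative Pell equation. There the unramified characters are supplied by genus theory, which is not available here.
\end{remark}

\section{The self-pairing of a pair of ternary quadratic forms}\label{sec:forms}

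In this section we express $\sigma(a)$, for $K$ cubic, as a product of local signs, and identify almost all of them with Legendre symbols.

\subsection*{Bhargava's parametrization}
Let $V(\Z)=\Z^{12}$ be the set of pairs $v=(A,B)$ of integral ternary quadratic forms, with coefficients $a_{ij},b_{ij}$ for $i\le j$. The group $G=\GL_2(\Z)\times\GL_3(\Z)$ acts on it. Let $M=(m_{ij})$ be the symmetric matrix of linear forms
\[ m_{ii}=2(a_{ii}x-b_{ii}y),\qquad m_{ij}=a_{ij}x-b_{ij}y\quad(i<j). \]
Put $f=\frac12\det M$ and $\disc v=\disc f$, and let $R_f$ be the cubic ring of the binary cubic form $f$. When $f$ is primitive, $\Spec R_f$ is the subscheme $f=0$ of $\PP^1_\Z$ \cite{Wo1}.

We call $v$ \defi{irreducible} if the four common zeros of $A$ and $B$ in $\PP^2$ define an $S_4$-quartic field. Let $V^0\subset V(\R)$ be the set of pairs with four distinct real common zeros. We use the following results of Bhargava.

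\begin{theorem}[Bhargava]\label{thm:bhargava}\leavevmode
\begin{enumerate}
\item[(a)] The $G$-orbits of irreducible $v\in V(\Z)\cap V^0$ with $R_f$ maximal correspond bijectively to pairs $(K,a)$, where $K$ is a noncyclic totally real cubic field and $1\ne a\in\Sel^{\rm ur}(K)$. Here $R_f=\OO_K$. If $\xi\in K^2$ is a nontrivial zero of $f$, then $K(\sqrt a)$ is the field of definition of the two lines that make up the conic with matrix $M(\xi)$.
\item[(b)] The number of irreducible orbits in $V(\Z)\cap V^0$ with $\disc v<X$ is asymptotic to $c_0X$, where $c_0$ is the volume of $G\backslash\{v\in V^0:\disc v<1\}$.
\item[(c)] The number of these orbits for which $R_f$ is not maximal at $p$ is $O(X/p^2)$, uniformly in $p$.
\end{enumerate}
\end{theorem}

For (a) see \cite{Bh1} and \cite[\S3.1]{Bh2}. Part (b) is proved in \cite[\S2]{Bh2}, and is stated in terms of volumes in \cite[\S3]{BH}. Part (c) is \cite[Proposition 23]{Bh2}. In the language of \cite{Bh2}, the ring $R_f$ is maximal at $p$ exactly when the quartic ring of $v$ is maximal and not overramified at $p$.

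\subsection*{The degeneracy scheme}
Write $v=(\ell,w)$, where $\ell=a_{11}x-b_{11}y$ and $w$ consists of the other ten coordinates. The last two rows of $M$ form the matrix
\[ T=\begin{pmatrix}m_{12}&m_{22}&m_{23}\\ m_{13}&m_{23}&m_{33}\end{pmatrix}, \]
which depends only on $w$. Let $(g_1,g_2,g_3)$ be the first row of the adjugate $\adj M$. These binary quadratic forms are the signed $2\times2$ minors of $T$, and $g_1=m_{22}m_{33}-m_{23}^2$.

Let $r(w)$ be the determinant of the $3\times3$ matrix of coefficients of $g_1,g_2,g_3$. The example $T=\left(\begin{smallmatrix}y&x&0\\x&0&y\end{smallmatrix}\right)$ shows that $r$ is a nonzero polynomial. Let $Y_w\subset\PP^1$ be the subscheme $g_1=g_2=g_3=0$.

\begin{definition}
Over a field of characteristic different from $2$, we call $w$ \defi{ordinary} if $Y_w$ is empty, or is a single reduced rational point $P$ with $m_{22}(P)\ne0$.
\end{definition}

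Suppose that $w\in\Z^{10}$ has $r(w)\neq0$ and is ordinary modulo an odd prime $p$. Then $Y_w\otimes\Z_p$ is finite and has empty generic fiber. By Nakayama's lemma it is isomorphic to $\Spec\Z/p^{e}\Z$ for an integer $e=e_p(w)\ge0$.

\begin{lemma}\label{lem:ordinary}
The nonordinary $w$ form a closed subset of $\mathbb A^{10}_{\Z[1/2]}$ of codimension at least $2$ in every fiber. For large $p$, a proportion $\gg1/p$ of the classes $w$ modulo $p^2$ are ordinary modulo $p$ and have $e_p(w)=1$.
\end{lemma}

\begin{proof}
The ordinary locus is open, because the family of schemes $Y_w$ is proper over $\mathbb A^{10}$. The triples $(w,P,z)\in\mathbb A^{10}\times\PP^1\times\PP^1$ with $zT(P)=0$ form a vector bundle of rank $7$ over $\PP^1\times\PP^1$. This is a geometrically irreducible variety of dimension $9$, and its image in $\mathbb A^{10}$ is the set where $Y_w$ is nonempty. The image contains the ordinary point $T=\left(\begin{smallmatrix}y&x&0\\0&0&y\end{smallmatrix}\right)$. So the nonordinary locus has dimension at most $8$.

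An ordinary $w$ in the image determines $P$ and $z$, so there are $p^9+O(p^8)$ such $w$ over $\F_p$. Near $P$, the scheme $Y_w$ is defined by
\[ m_{22}m_{13}-m_{12}m_{23}=m_{22}m_{33}-m_{23}^2=0 . \]
Fix one of the $p$ lifts of $P$ to $\Z/p^2\Z$. By varying $m_{13}$ and $m_{33}$, we see that it satisfies these equations for a proportion $p^{-2}$ of the lifts of $w$. Hence $e_p=1$ for a proportion at least $1-1/p$ of the lifts.
\end{proof}

\subsection*{The local signs}
Let $\Omega_p\subset V(\Z_p)$ be the open set, of full measure, on which $\disc(f)\Res(f,g_1)\ne0$. For $v\in\Omega_p$, write $R_f\otimes\Q_p=\prod K_\pp$ as a product of fields. Choose a zero $\xi_\pp\in K_\pp^2$ of $f$ with coprime integral coordinates that defines this factor. Then $d_\pp=-g_1(\xi_\pp)$ is nonzero, and is well defined up to the square of a unit.

\begin{definition}
Put $\sigma_p(v)=0$ if $R_f$ is not maximal at $p$. Otherwise put $\sigma_p(v)=(-1)^j$, where $j$ is the number of $\pp$ for which $d_\pp$ is a nonsquare of valuation congruent to $2$ modulo $4$.
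\end{definition}

By Hensel's lemma, $\sigma_p$ is locally constant on $\Omega_p$.

\begin{proposition}\label{prop:formula}
Let $v=(\ell,w)$ correspond to $(K,a)$ as in Theorem \textup{\ref{thm:bhargava}(a)}, and suppose that $r(w)\ne0$.
\begin{enumerate}
\item[(a)] We have $\sigma(a)=\prod_p\sigma_p(v)$.
\item[(b)] Let $w$ be ordinary modulo an odd prime $p$. If $e_p(w)=0$, then $\sigma_p(v)=1$. Otherwise let $P$ be the point of $Y_w(\F_p)$. Then
\[ \sigma_p(v)=\leg{m_{12}(P)^2-2m_{22}(P)\,\ell(P)}{p}^{e_p(w)}. \]
\end{enumerate}
\end{proposition}

\begin{proof}
The restriction of the conic $M(\xi)$ to the first coordinate line has discriminant $-g_1(\xi)$. This is nonzero, since $g_1$ is a nonzero quadratic form and $\xi$ is a point of degree $3$. So we may take $a=-g_1(\xi)$. Let $\mathfrak j$ be the fractional ideal generated by the coordinates $\xi_1,\xi_2$. Then $\mathfrak a=\mathfrak j\mathfrak r$, where $\ord_\pp\mathfrak r=\frac12\ord_\pp d_\pp$. We have $\chi_a(\pp)=-1$ exactly when $d_\pp$ is a nonsquare, so $\chi_a(\mathfrak r)=\prod_p\sigma_p(v)$.

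Since $\Spec\OO_K$ is the subscheme $f=0$, the different of $K$ is $(f_x(\xi),f_y(\xi))\,\mathfrak j^{-2}$. By Euler's identity the vector $(f_x(\xi),f_y(\xi))$ is proportional to $(\xi_2,-\xi_1)$. So the different is in the class of $\mathfrak j^{-1}$. By Hecke's theorem \cite[Theorem 176]{He} this class is a square in $C_K$. Hence $\chi_a(\mathfrak j)=1$, which proves (a).

Now let $\pp$ lie above an odd prime $p$. The matrix $M(\xi_\pp)$ has rank $2$ modulo $\pp$. Indeed, otherwise $f$ would lie in the square of the maximal ideal of $\PP^1_\Z$ at the point $\pp$, and $\Spec\OO_K$ would not be regular there. Therefore
\[ -\adj M(\xi_\pp)=\kappa\,(z_iz_j)_{i,j}, \]
where $\kappa$ is a unit and $z$ is a primitive vector in the kernel of $M(\xi_\pp)$. So $d_\pp=\kappa z_1^2$, and the $g_i(\xi_\pp)$ generate the ideal $(z_1)$.

Since $2f=\sum_j m_{1j}g_j$, the scheme $Y_w\otimes\Z_p$ is contained in $\Spec(\OO_K\otimes\Z_p)$, and its length at $\pp$ is $\ord_\pp z_1$. If $e_p(w)=0$, then every $d_\pp$ is a unit. If $e_p(w)>0$, the same holds except at the prime $\pp$ given by $P$. That prime has residue field $\F_p$ and $\ord_\pp z_1=e_p(w)$, so $\sigma_p(v)=\leg{\kappa}{p}^{e_p(w)}$. Modulo $\pp$ we have $z_1=0$ and $m_{22}(P)z_2+m_{23}(P)z_3=0$, which forces $z_3\ne0$. Finally, $\kappa z_3^2=(m_{12}^2-m_{11}m_{22})(\xi_\pp)$ and $m_{11}=2\ell$. This proves (b).
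\end{proof}

\section{Signature ranks of totally real cubic fields}\label{sec:cubic}

Let $\mathcal K(X)$ be the set of isomorphism classes of noncyclic totally real cubic fields of discriminant less than $X$. By Davenport and Heilbronn, $\#\mathcal K(X)$ is asymptotic to a positive multiple of $X$. There are only $O(X^{1/2})$ cyclic cubic fields, so omitting them changes no density.

\subsection*{Equidistribution of the self-pairing}

\begin{theorem}\label{thm:equi}
We have $\sum_{K\in\mathcal K(X)}\bigl(N_+(K)-N_-(K)\bigr)=o(X)$.
\end{theorem}

\begin{proof}
For irreducible $v\in V(\Z)\cap V^0$, put $\sigma(v)=\sigma(a)$ if $v$ corresponds to $(K,a)$, and put $\sigma(v)=0$ if $R_f$ is not maximal. We must estimate the sum $\Sigma$ of $\sigma(v)$ over irreducible orbits with $\disc v<X$. Put $H=X^{1/12}$ and fix $\eps>0$.

Choose a finite disjoint union $\mathcal B$ of bounded coordinate boxes in $\{v\in V^0:\disc v<1\}$, of volume greater than $c_0-\eps$, such that no two points of $\mathcal B$ are $G$-equivalent. By Hilbert irreducibility, all but $o(X)$ lattice points of $H\mathcal B$ are irreducible. By Theorem \ref{thm:bhargava}(b), these points represent all but $\eps X+o(X)$ of the orbits in $\Sigma$.

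Let $W\geq 2$. Call $w$ \defi{good} if $r(w)\ne0$, if $w$ is ordinary modulo every prime $p>W$, and if
\[ q(w)=\prod_{p>W,\ e_p(w)\text{ odd}}p \]
is greater than $1$. We count the points $(\ell,w)\in H\mathcal B$ at which each condition fails. The first fails at $o(X)$ points. By Lemma \ref{lem:ordinary} and Ekedahl's sieve \cite[Theorem 3.3]{Bh3}, the second fails at $O_{\mathcal B}(X/W)+o(X)$ points. The third fails at $o(X)$ of the remaining points, by the second part of Lemma \ref{lem:ordinary}, the Chinese remainder theorem and the divergence of $\sum1/p$. In addition, by Theorem \ref{thm:bhargava}(c), only $O(X/W)$ irreducible points of $H\mathcal B$ have $R_f$ nonmaximal at some $p>W$. Fix $W$ so large that all of these exceptions together number at most $\eps X+o(X)$.

Each $\sigma_p$ is locally constant on an open set of full measure. So there are an integer $Q$, with no prime factor greater than $W$, and a function $u:V(\Z/Q\Z)\to\{0,\pm1\}$ that agrees with $\prod_{p\le W}\sigma_p$ outside a proportion $\eps$ of the residue classes. Proposition \ref{prop:formula} now gives
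\[ \Sigma=\sum_{w\text{ good}}\ \sum_{\ell:\,(\ell,w)\in H\mathcal B}u(\ell,w)\leg{m_{12}(P)^2-2m_{22}(P)\ell(P)}{q(w)}+O(\eps X)+o(X), \]
with an absolute constant in $O(\eps X)$. Here $P\in\Z^2$ depends only on $w$, and reduces to the point of $Y_w(\F_p)$ for each $p\mid q(w)$.

Fix a good $w$ and put $q=q(w)$. Split the inner sum according to the box and to the class of $\ell$ modulo $Q$, and write $\ell=\ell_0+Q\ell'$. Since $2Qm_{22}(P)$ is prime to $q$, each piece is $0$ or
\[ \pm\sum_{\ell'}\leg{\ell'(P)+c}{q}, \]
where $c\in\Z$ and $\ell'$ runs over a box with sides $O_{\mathcal B}(H)$. The forms $g_1,g_2,g_3$ are linearly independent, have coefficients $O_{\mathcal B}(H^2)$, and vanish at $P$ modulo $q$. By Proposition \ref{prop:burgess}, each piece is $O_{\mathcal B}(H^{2-1/5000})$. There are $O_{\mathcal B}(H^{10})$ choices of $w$, so the double sum is $o(X)$. Since $\eps$ was arbitrary, the theorem follows.
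\end{proof}

\begin{remark}
Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR} also isolate a variable on which the modulus of a quadratic symbol does not depend, in their study of the spin of prime ideals. In our case the modulus can be as large as $H^6$. A single variable of size $H$ is too short for Burgess's bound, which is why both coefficients of $\ell$ are used.
\end{remark}

\subsection*{The densities}

\begin{theorem}\label{thm:cubic}
Order totally real cubic fields $K$ by discriminant.
\begin{enumerate}
\item[(a)] The fields with $\sgnrk(E_K)=3$ have lower density at least $1/8$. More precisely, the upper limit of the mean of $\#C_K^+/\#C_K$ is at most $15/8$.
\item[(b)] The fields for which $C_K^+\to C_K$ splits have lower density at least $7/8$.
\item[(c)] The fields with $\sgnrk(E_K)=2$ have lower density at least $3/8$, and those with $\sgnrk(E_K)=1$ have upper density at most $1/8$.
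\end{enumerate}
\end{theorem}

\begin{proof}
The means of $2^\rho$ and $2^{\rho^+}$ over $\mathcal K(X)$ tend to $5/4$ and $2$, by \cite[Theorem 5]{Bh2} and \cite[Theorem 1]{BV}. Since $N_++N_-=2^\rho-1$, Theorem \ref{thm:equi} shows that $N_+$ and $N_-$ each have mean $1/8$.

By Lemma \ref{lem:units}, the upper limit of the mean of $2^{\rho_\infty}=\#C_K^+/\#C_K$ is at most $2-1/8$. We have $2^{\rho_\infty}\ge2$ unless $\sgnrk(E_K)=3$, so (a) follows.

The fields with $N_+(K)=0$ have lower density at least $7/8$, and they satisfy $\rho_\infty=\rho^+-\rho$. This proves (b).

By the Armitage--Fr\"ohlich theorem (see \cite[\S3]{DV}), $\rho^+-\rho$ is $0$ or $1$. So a field with $N_+(K)=0$ does not have signature rank $1$, and it has signature rank $2$ if $\rho^+=\rho+1$. The quantity $2^{\rho+1}-2^{\rho^+}$ is nonnegative, has mean $1/2$, and is at least $1$ when $\rho^+=\rho$. Hence $\rho^+=\rho+1$ with lower density at least $1/2$. Since $1/2-1/8=3/8$, this proves (c).
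\end{proof}

\begin{remark}
The constant in (a) cannot be improved using these means alone. They are consistent with three quarters of the fields having $(\rho,\rho^+)=(0,1)$ and the remaining quarter having $(\rho,\rho^+)=(1,1)$. In that case exactly one eighth would have units of every signature.
\end{remark}

\section{Self-adjoint operators and the narrow class number}\label{sec:operators}

From now on $n=2m+1\ge3$ is odd. The letter $L$ runs over the finitely many isometry classes of positive definite unimodular integral lattices of rank $n$. Let $O(L)$ be the isometry group of $L$ and $S(L)$ the lattice of self-adjoint endomorphisms of $L$. Write $f_B$ for the characteristic polynomial of an endomorphism $B$.

\begin{definition}
For a monic $f\in\Z[x]$ of degree $n$, let $c(f)$ be the number of isomorphism classes of pairs $(L,B)$ with $B\in S(L)$ and $f_B=f$. Let $t(f)$ be the sum of the squares of the roots of $f$.
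\end{definition}

The form $\tr B^2=t(f_B)$ is positive definite on $S(L)$, so $c(f)$ is finite.

\begin{proposition}\label{prop:parity}
Let $f$ be irreducible and put $K=\Q[x]/(f)$. Every pair counted by $c(f)$ has automorphism group $\{\pm1\}$. If $c(f)$ is odd, then $K$ is totally real and has odd narrow class number.
\end{proposition}

\begin{proof}
Given $(L,B)$, identify $L\otimes\Q$ with $K$ so that $B$ acts as $x$. Then $L$ becomes a lattice $I\subset K$ stable under $x$, and the form becomes $\Tr(\delta\alpha\beta)$ for some $\delta\in K^*$. Positivity means that $K$ is totally real and $\delta$ is totally positive. Unimodularity means that $\delta I$ is the trace dual $I^\vee$. The isomorphisms are $(I,\delta)\sim(\kappa I,\kappa^{-2}\delta)$ for $\kappa\in K^*$, so the automorphisms are $\pm1$.

For an order $\OO\subset K$, consider the pairs $(J,\eta)$ in which $J$ is an invertible $\OO$-ideal, $\eta$ is totally positive, and $\eta J^2=\OO$. Let $\mathcal H(\OO)$ be the group of these pairs modulo the pairs $(\kappa\OO,\kappa^{-2})$. It is killed by $2$. Since $(JI)^\vee=J^{-1}I^\vee$, it acts by $(I,\delta)\mapsto(JI,\eta\delta)$ on the classes for which $I$ has multiplier ring $\OO$.

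This action is free. Indeed, if $(J,\eta)$ fixes a class, we may rescale it so that $\eta=1$ and $JI=I$. Then $J$ and $J^{-1}$ are both contained in $\OO$, so $J=\OO$.

If $c(f)$ is odd, it follows that $\mathcal H(\OO)$ is trivial for some $\OO$. Taking $J=\OO$ shows that every totally positive unit of $\OO$ is a square in $\OO^*$. As $\OO^*/\OO^{*2}$ has order $2^n$, the order $\OO$ has units of every signature. Thus any invertible $J$ with $J^2$ principal occurs in a pair $(J,\eta)$, and is therefore principal. So the Picard group of $\OO$ has odd order, and so does its quotient $C_K=C_K^+$.
\end{proof}

\begin{remark}
The dictionary between symmetric matrices and ideal classes is classical. See Wood \cite{Wo2} for a general form, which underlies \cite{HSV,Si}. For cubic orders, the group $\mathcal H(\OO)$ appears in \cite[\S3]{BV}. Leslie and Pollack \cite{LP} relate such counts in degree $3$ to the Fourier coefficients of a modular form on $G_2$.
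\end{remark}

\subsection*{The parity of the mass}
Let $p$ be an odd prime. The quadratic space $L/pL$ has determinant $1$, so it is isometric to the standard space $\F_p^n$. By Minkowski's lemma, $O(L)$ injects into $O(L/pL)$.

\begin{lemma}\label{lem:mass}
If $p\equiv3\pmod8$, then the index of $O(L)$ in $O(L/pL)$ is odd if and only if $L\simeq\Z^n$.
\end{lemma}

\begin{proof}
We have $\#O_n(\F_p)=2p^{m^2}\prod_{i=1}^m(p^{2i}-1)$ and $\ord_2(p^{2i}-1)=3+\ord_2i$. So this order has $2$-adic valuation $3m+1+\ord_2(m!)$. The same is true of $\#O(\Z^n)=2^nn!$.

Conversely, suppose the index is odd. Then $O(L)$ contains a conjugate of every $2$-subgroup of $O_n(\F_p)$. Apply this to the subgroup generated by the sign changes and the transpositions $(2j-1,\,2j)$ for $1\le j\le m$. An involution of $L$ that is a reflection modulo $p$ is itself a reflection. So $O(L)$ contains distinct commuting reflections $s_1,\dots,s_n$, and reflections $t_1,\dots,t_m$ with $t_js_{2j-1}t_j=s_{2j}$.

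Let $v_i$ and $u_j$ be primitive vectors of $L$ negated by $s_i$ and $t_j$. They have norm $1$ or $2$, because $L$ is unimodular. The $v_i$ are pairwise orthogonal, and we may choose their signs so that $t_jv_{2j-1}=v_{2j}$. If these two vectors have norm $2$, then $v_{2j-1}-v_{2j}$ is a multiple of $u_j$ of norm $4$, so it is $\pm2u_j$. In that case $u_j$ and $s_{2j}u_j$ are orthonormal. So in either case the plane spanned by $v_{2j-1}$ and $v_{2j}$ contains two orthonormal vectors of $L$. Hence $L$ contains $n-1$ orthonormal vectors, and $L\simeq\Z^n$.
\end{proof}

\section{Theta series modulo 2}\label{sec:theta}

We need the following form of the $q$-expansion principle \cite[VII, Corollaire 3.12]{DR}; see also \cite[Theorem 2.3]{An}.

\begin{theorem}[Deligne--Rapoport]\label{thm:DR}
Let $F$ be a modular form of integral weight for $\Gamma(N)$ with Fourier coefficients in $\Z[\zeta_N]$, and let $\lambda$ be a prime of $\Z[\zeta_N]$ above $2$. Let $2^b$ be the exact power of $2$ dividing $N$, and let $\gamma\in\Gamma_0(2^b)$. Then the least $\lambda$-adic valuation of a Fourier coefficient is the same for $F$ and for $F|\gamma$.
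\end{theorem}

Fix a power $p^a$ of an odd prime, an integer $D\ge1$ prime to $p$, and monic polynomials $h,h'\in\Z[x]$ of degree $n$. For $B\in S(L)$ and an integer $t\ge0$, put
\begin{equation}\label{eq:gamma}
\Phi(B)=\sum_{\substack{Y\in S(L)/p^aS(L)\\ f_Y\equiv h\ (p^a)}}e\Bigl(\frac{-2\tr(BY)}{p^a}\Bigr),
\qquad
b_t=\sum_L\frac{2}{\#O(L)}\sum_{\substack{B\in S(L),\ \tr B^2=t\\ f_B\equiv h'\ (D)}}\Phi(B).
\end{equation}
Note that $S(L)/p^aS(L)$ is the set of self-adjoint endomorphisms of $L/p^aL$.

\begin{proposition}\label{prop:transfer}
Let $\mathcal F$ be the set of monic $f\in\Z[x]$ of degree $n$ with $f\equiv h\pmod{p^a}$ and $f\equiv h'\pmod D$. Suppose that every $f\in\mathcal F$ is irreducible, and that $b_t$ is an odd integer for some $t$. Then $c(f)$ is odd for some $f\in\mathcal F$.
\end{proposition}

\begin{proof}
Put
\[ F_L(\tau)=\frac2{\#O(L)}\sum_{B\in S(L),\ f_B\in\mathcal F}e\bigl(\tau\tr B^2/p^a\bigr). \]
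By Proposition \ref{prop:parity}, every orbit of $O(L)$ in this sum has size $\#O(L)/2$. So $F_L$ has integer coefficients, and
\begin{equation}\label{eq:F}
\sum_LF_L=\sum_{f\in\mathcal F}c(f)\,e\bigl(\tau\,t(f)/p^a\bigr).
\end{equation}

The lattice $S(L)$ has rank $d=n(n+1)/2$. Diagonalizing $L$ at each odd prime shows that the determinant of the form $\tr(BY)$ on $S(L)$ is a power of $2$.

Suppose first that $d$ is even. Give $\Lambda=p^aD\,S(L)$ the integer-valued quadratic form $\tr B^2/p^a$, whose bilinear form is $2\tr(BY)/p^a$. The dual lattice $\Lambda^*$ contains $S(L)$, and the $p$-part of $\Lambda^*/\Lambda$ is $S(L)/p^aS(L)$. The theta series of the cosets of $\Lambda$ in $\Lambda^*$ have weight $d/2$, and transform under $\SL_2(\Z)$ by the Weil representation of $\Lambda^*/\Lambda$ (see \cite{Sch}).

This representation is the tensor product of the Weil representations of the $p$-part and the prime-to-$p$ part. The first factors through $\SL_2(\Z/p^a\Z)$, and on it $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ acts as an eighth root of unity times the unitary Fourier transform. The second factors through $\SL_2(\Z/N'\Z)$ for some $N'$ prime to $p$, which we take to be divisible by $8$ and independent of $L$. In particular, each $F_L$ is a modular form for $\Gamma(N)$ with $N=p^aN'$.

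Choose $\gamma\in\SL_2(\Z)$ congruent to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo $p^a$ and to the identity modulo $N'$. The condition defining $F_L$ is the product of a condition on the $p$-part and a condition on the prime-to-$p$ part. Hence
\begin{equation}\label{eq:transform}
F_L|\gamma=\zeta_L\,p^{-ad/2}\,\frac2{\#O(L)}\sum_{B\in S(L),\ f_B\equiv h'\ (D)}\Phi(B)\,e\bigl(\tau\tr B^2/p^a\bigr),\qquad\zeta_L^8=1.
\end{equation}

Let $\lambda$ be a prime of $\Z[\zeta_N]$ above $2$. By Theorem \ref{thm:DR}, each $F_L|\gamma$ is $\lambda$-integral. Since $\zeta_L\equiv1\pmod\lambda$, we obtain
\[ p^{ad/2}\sum_LF_L|\gamma\equiv\sum_t b_t\,e(\tau t/p^a)\not\equiv0\pmod\lambda . \]
By Theorem \ref{thm:DR} again, the series \eqref{eq:F} is nonzero modulo $2$. So some $c(f)$ is odd.

If $d$ is odd, replace $S(L)$ by $S(L)\oplus\Z$ with the form $(\tr B^2+x^2)/p^a$, and impose no condition on $x$. This multiplies $F_L$ by $\sum_xe(\tau x^2/p^a)$, and multiplies the right side of \eqref{eq:transform} by $p^{a/2}\sum_xe(\tau p^ax^2)$. Both sums are congruent to $1$ modulo $2$, so the same argument applies.
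\end{proof}

\begin{remark}
Nonvanishing of modular forms modulo a prime has long been used to prove that class numbers of quadratic fields are indivisible by an odd prime; see Bruinier \cite{Br}, and the related arguments of Hartung \cite{Ha} and Wiles \cite{Wi}. The comparison of two cusps above follows that tradition.
\end{remark}

\section{Totally real fields with odd narrow class number}\label{sec:odd}

We apply Proposition \ref{prop:transfer} twice. The constant term $b_0$ produces one field, totally ramified at $p$, with no further control on its Galois group. That field then supplies a nonzero higher coefficient, which lets us change the behavior at $p$ while keeping it fixed at other primes.

\subsection*{A totally ramified prime}

\begin{proposition}\label{prop:eisenstein}
For every prime $p\equiv3\pmod8$ there is a monic $f_0\in\Z[x]$ of degree $n$ such that $f_0\equiv x^n-p\pmod{p^2}$ and $c(f_0)$ is odd.
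\end{proposition}

\begin{proof}
Take $a=2$, $h=x^n-p$ and $D=1$. Every $f\in\mathcal F$ is an Eisenstein polynomial, so is irreducible.

If $f_Y\equiv h\pmod{p^2}$, then $Y$ is nilpotent modulo $p$. It has rank $n-1$ modulo $p$, because $p^2\nmid\det Y$. So $L/p^2L$ is a cyclic module for $Y$, by Nakayama's lemma. Lemma \ref{lem:cyclic} gives
\[ \Phi(0)=\tfrac12\#O(L/p^2L)=\tfrac12\,p^{n(n-1)/2}\,\#O(L/pL). \]
Therefore $b_0=p^{n(n-1)/2}\sum_L[O(L/pL):O(L)]$, which is odd by Lemma \ref{lem:mass}. Now apply Proposition \ref{prop:transfer}.
\end{proof}

\subsection*{Changing the splitting type}

\begin{proposition}\label{prop:change}
Let $p$ and $f_0$ be as in Proposition \textup{\ref{prop:eisenstein}}. Let $h\in\Z[x]$ be monic of degree $n$ and squarefree modulo $p$. Let $D$ be prime to $p$, and suppose that $f_0$ is irreducible modulo some prime factor of $D$. Then there is a monic irreducible $f\in\Z[x]$ of degree $n$ with
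\[ f\equiv h\pmod p,\qquad f\equiv f_0\pmod D,\qquad c(f)\text{ odd}. \]
\end{proposition}

\begin{proof}
Take $a=1$, $h'=f_0$ and $t=t(f_0)$. The hypothesis on $D$ makes every $f\in\mathcal F$ irreducible. Only finitely many monic integer polynomials $g$ of degree $n$ have real roots and $t(g)=t$. After replacing $D$ by a multiple prime to $p$, we may assume that $f_0$ is the only one of them congruent to $f_0$ modulo $D$.

Then $b_t$ is the sum of $\Phi(B)$ over the $c(f_0)$ classes of pairs $(L,B)$ with $f_B=f_0$. For each of them, $-2B$ is nilpotent of rank $n-1$ modulo $p$. By Proposition \ref{prop:nilpotent}, each $\Phi(B)$ is an odd integer. So $b_t$ is odd, and Proposition \ref{prop:transfer} applies.
\end{proof}

\begin{theorem}\label{thm:odd}
For every odd $n\ge3$ there are infinitely many totally real $S_n$-fields of degree $n$ with odd narrow class number.
\end{theorem}

\begin{proof}
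Fix a prime $p\equiv3\pmod8$ with $p>n$. Take $f_0$ from Proposition \ref{prop:eisenstein}, and put $K_0=\Q[x]/(f_0)$. The prime $p$ is totally and tamely ramified in $K_0$, so the Galois group of $f_0$ contains an $n$-cycle. By Chebotarev's theorem, $f_0$ is irreducible modulo some prime $p_0\ne p$.

Suppose that $K_1,\dots,K_j$, with $j\ge0$, are fields as in the theorem that are unramified at $p$. We construct another. For $1\le i\le j$, the Galois closures of $K_i$ and $K_0$ differ, because only the second is ramified at $p$. So there is a prime $p_i\nmid p\disc f_0$ that splits completely in exactly one of $K_i$ and $K_0$.

Apply Proposition \ref{prop:change} with $D=p_0p_1\cdots p_j$, and with $h$ congruent modulo $p$ to a product of irreducible polynomials of degrees $2$ and $n-2$. Let $K=\Q[x]/(f)$ be the resulting field. By Proposition \ref{prop:parity}, it is totally real with odd narrow class number. It is unramified at $p$. Each $p_i$ splits in $K$ as it does in $K_0$, so $K$ is not isomorphic to any of $K_1,\dots,K_j$.

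The Galois group of $f$ is transitive, and contains an element of cycle type $(2,n-2)$. Since $n-2$ is odd, it contains a transposition and an $(n-2)$-cycle. We claim that it is primitive. A proper block with more than one element has size at least $3$, because $n$ is odd. The block containing a fixed point of the $(n-2)$-cycle is stable under that cycle and meets its support. So this block has at least $n-1$ elements, which is impossible. Finally, a primitive group containing a transposition is $S_n$.
\end{proof}

\begin{corollary}\label{cor:all}
In every degree at least $2$ there are infinitely many totally real fields with odd narrow class number.
\end{corollary}

\begin{proof}
It remains to treat the degree $2^an$, with $n\geq 1$ odd and $a\ge1$. Let $K$ be a field of degree $n$ from Theorem \ref{thm:odd}, or $K=\Q$ if $n=1$. An $n$-cycle has odd order, so by Chebotarev's theorem infinitely many primes $p\equiv1\pmod{2^{a+1}}$ are inert in $K$. For such a $p$, let $F\subset\Q(\zeta_p)$ be the subfield of degree $2^a$. Then $KF$ is totally real, and exactly one prime of $K$ ramifies in $KF$.

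The rest is a standard argument of Iwasawa. Let $F'$ be the narrow Hilbert $2$-class field of $KF$. It is a Galois $2$-extension of $K$. If $F'\ne KF$, then an inertia group above $p$ is a proper subgroup of the Galois group of $F'/K$, so it lies in a normal subgroup of index $2$. This gives a quadratic extension of $K$ unramified at all finite primes, which is a contradiction. So $KF$ has odd narrow class number. As $p$ varies, we obtain infinitely many fields.
\end{proof}

\appendix

\section{Two character sums}\label{app}

\subsection*{A sum over binary linear forms}
The following estimate is proved by Burgess's method \cite{Bu}. Alsetri and Shao \cite{AS} prove a Burgess bound for arbitrary proper progressions of rank $2$ to a prime modulus. We need composite moduli, but the hypothesis on quadratic forms makes the counting step elementary.

\begin{proposition}\label{prop:burgess}
Let $q>1$ be odd and squarefree, let $H\ge2$, and let $P=(x_0,y_0)\in\Z^2$ satisfy $\gcd(x_0,y_0,q)=1$. Suppose that three linearly independent integral binary quadratic forms, with coefficients at most $H^2$ in absolute value, vanish at $P$ modulo $q$. Let $\mathcal I$ be the set of integral binary linear forms whose coefficients lie in two given intervals of length at most $H$. Then for every $c\in\Z$,
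\[ \Sigma=\sum_{\ell\in\mathcal I}\leg{\ell(P)+c}{q}\ll H^{2-1/5000}, \]
with an absolute implied constant.
\end{proposition}

\begin{proof}
We may assume that $H$ is large. The sum over any $q\times q$ square vanishes, so $\Sigma\ll qH$. We may therefore also assume that $q>H^{1/2}$.

The quadratic forms vanishing at $P$ modulo $q$ make up a lattice $\Lambda$ of index $q$ in $\Z^3$. By hypothesis its successive minima are $O(H^2)$. Hence $q\ll H^6$, and $\Lambda$ has $O(H^6/q)$ elements with coefficients $O(H^2)$.

Put $Z=H^{19/20}$ and $J=\lfloor H^{1/40}\rfloor$. Let $\mathcal M$ be the set of forms $\mu=\alpha x+\beta y$ such that $\beta\in(Z/2,Z]$ is a prime not dividing $q$, $0<\alpha<\beta$, and $\mu(P)$ is prime to $q$. These forms are primitive and pairwise nonproportional. For given $\beta$, each prime factor of $q$ excludes at most one residue class of $\alpha$. Inclusion--exclusion gives $\#\mathcal M\gg Z^2H^{-\eps}$.

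Translating $\mathcal I$ by $j\mu$, with $1\le j\le J$ and $\mu\in\mathcal M$, changes $\Sigma$ by $O(H^{2-1/40})$. Averaging over $j$ and $\mu$ gives
\begin{equation}\label{eq:shift}
|\Sigma|\le\Sigma'+O(H^{2-1/40}),\qquad
\Sigma'=\frac1{J\,\#\mathcal M}\sum_{z\bmod q}\nu(z)\,\Bigl|\sum_{j=1}^J\leg{z+j}{q}\Bigr|,
\end{equation}
where $\nu(z)$ is the number of $(\ell,\mu)\in\mathcal I\times\mathcal M$ with $\ell(P)+c\equiv z\mu(P)\pmod q$. Clearly $\sum\nu(z)\ll H^2\#\mathcal M$. We claim that
\begin{equation}\label{eq:energy}
\sum_z\nu(z)^2\ll H^4+H^{8+\eps}/q .
\end{equation}

The left side counts the solutions of $(\ell_1(P)+c)\mu_2(P)\equiv(\ell_2(P)+c)\mu_1(P)\pmod q$. For each $(\mu_1,\mu_2)$ that has a solution, subtract one solution $(\ell_1,\ell_2)$ from all the others. It is then enough to count quadruples in which $\ell_1$ and $\ell_2$ have coefficients at most $H$ in absolute value and
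\[ g=\ell_1\mu_2-\ell_2\mu_1\in\Lambda . \]
Such a quadruple is determined by $(g,\mu_1,\ell_1,\mu_2)$, and there are $O(H^6/q)$ choices of $g$.

Fix $g$ and $\mu_1$, and let $\pi\in\Z^2$ be a primitive zero of $\mu_1$. Then $\ell_1(\pi)\mu_2(\pi)=g(\pi)$. An integral linear form is determined modulo $\Z\mu_1$ by its value at $\pi$. So each value is taken by $O(H/Z)$ forms $\ell_1$ and by $O(1)$ forms $\mu_2$. There are two cases.
\begin{itemize}
\item If $g(\pi)\ne0$, the divisor bound leaves $O(H^{1+\eps}/Z)$ pairs $(\ell_1,\mu_2)$. Summing over $\mu_1$ gives $O(H^{2+\eps})$ quadruples for each $g$.
\item If $g(\pi)=0$, then $\ell_1(\pi)=0$ or $\mu_2(\pi)=0$, which leaves $O(H^2)$ pairs. This case occurs for at most two $\mu_1$ if $g\ne0$, and for $O(H^2)$ forms $\mu_1$ if $g=0$.
\end{itemize}
This proves \eqref{eq:energy}.

Since $q$ is squarefree, Weil's bound gives Burgess's moment estimate \cite{Bu}
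\[ \sum_{z\bmod q}\Bigl|\sum_{j=1}^J\leg{z+j}{q}\Bigr|^{2k}\ll_{k,\eps}q^\eps\bigl(qJ^k+q^{1/2}J^{2k}\bigr). \]
By H\"older's inequality,
\begin{align*}
\Bigl(\frac{\Sigma'}{H^2}\Bigr)^{2k}
&\ll\frac{\sum\nu(z)^2}{(H^2\#\mathcal M)^2}\;q^\eps\bigl(qJ^{-k}+q^{1/2}\bigr)\\
&\ll H^{1/5+\eps}\bigl(H^{-4}+q^{-1}\bigr)\bigl(qH^{-k/40}+q^{1/2}\bigr).
\end{align*}
Take $k=100$. Since $H^{1/2}<q\ll H^6$, the right side is $O(H^{-1/20+\eps})$. Together with \eqref{eq:shift}, this proves the proposition.
\end{proof}

\subsection*{A sum over self-adjoint operators}
Let $p$ be an odd prime and $n=2m+1$. Let $W$ be a free module of rank $n$ over $R=\Z/p^a\Z$ with a perfect symmetric bilinear form. Such forms are classified by their determinant modulo squares.

For a monic $h\in R[x]$ of degree $n$, put $A=R[x]/(h)$, and let $\psi:A\to R$ give the coefficient of $x^{n-1}$. The form $\psi(\alpha\beta)$ on $A$ is perfect. Hence the perfect symmetric forms on $A$ for which $x$ is self-adjoint are
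\begin{equation}\label{eq:forms}
(\alpha,\beta)\mapsto\psi(\delta\alpha\beta),\qquad\delta\in A^*.
\end{equation}
Changing the generator of the $A$-module $A$ multiplies $\delta$ by a square. Multiplying $\delta$ by $c\in R^*$ multiplies the determinant by $c^n$, which is $c$ modulo squares.

\begin{lemma}\label{lem:cyclic}
Suppose that $h\equiv x^n\pmod p$. The self-adjoint $Y$ with $f_Y=h$ for which $W$ is a cyclic $R[Y]$-module form a single orbit of $O(W)$, with stabilizer $\{\pm1\}$.
\end{lemma}

\begin{proof}
The ring $A$ is local with residue field $\F_p$, so $A^*/A^{*2}=\F_p^*/\F_p^{*2}$. Exactly one of the two classes of $\delta$ in \eqref{eq:forms} gives a form isometric to $W$. The stabilizer is $\{\alpha\in A:\alpha^2=1\}=\{\pm1\}$.
\end{proof}

\begin{proposition}\label{prop:nilpotent}
Let $R=\F_p$, let $U$ be a self-adjoint nilpotent operator of rank $n-1$ on $W$, and let $h$ be squarefree. Then for some integer $b\ge0$,
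\[ \sum_{Y\text{ self-adjoint},\ f_Y=h}e\bigl(\tr(UY)/p\bigr)=(-1)^mp^b . \]
\end{proposition}

\begin{proof}
Put $W_i=\ker U^i$, so that $W_i^\perp=W_{n-i}$. Choose a basis $e_1,\dots,e_n$ adapted to this flag whose Gram matrix is antidiagonal with constant antidiagonal entries. A matrix $Y$ is then self-adjoint exactly when $Y_{ij}=Y_{n+1-j,\,n+1-i}$ for all $i,j$.

Let $\Gamma\subset O(W)$ be the stabilizer of the flag. Let $\mathcal U$ be the set of strictly upper triangular self-adjoint matrices with no zero on the superdiagonal. By Lemma \ref{lem:cyclic}, every element of $\mathcal U$ is conjugate to $U$ under $O(W)$, and the conjugating element preserves the flag. Hence $\#\mathcal U=\#\Gamma/2$, and our sum equals
\[ \frac1{\#\mathcal U}\sum_{f_Y=h}\ \sum_{U'\in\mathcal U}e\bigl(\tr(U'Y)/p\bigr). \]

An element of $\mathcal U$ has $m$ independent nonzero entries on the superdiagonal. Let $b$ be the number of independent entries above the superdiagonal. The inner sum vanishes unless $Y_{ij}=0$ for all $i\ge j+2$. In that case it equals $p^b\prod_{i=1}^m\epsilon_i$, where $\epsilon_i=p-1$ if $Y_{i+1,i}=0$ and $\epsilon_i=-1$ otherwise.

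If $Y_{i+1,i}=0$ for some $i\le m$, then $Y$ preserves $W_i$ and $W_i^\perp\supset W_i$. It has the same characteristic polynomial on $W_i$ and on the dual space $W/W_i^\perp$. This is impossible, because $h$ is squarefree. So our sum is $(-1)^mp^b\,\#\mathcal Y/\#\mathcal U$, where $\mathcal Y$ is the set of self-adjoint $Y$ with $f_Y=h$ such that $W_i$ is spanned by $e_1,Ye_1,\dots,Y^{i-1}e_1$ for every $i$.

It remains to show that $\#\mathcal Y=\#\Gamma/2$. Given $Y\in\mathcal Y$, use $e_1$ to identify $W$ with $A$. Then $W_i$ consists of the polynomials of degree less than $i$. The condition $W_1^\perp=W_{n-1}$ says that $\delta$ in \eqref{eq:forms} is a scalar. Its class modulo squares is fixed by the determinant of $W$, and rescaling $e_1$ changes it by any square. So any two elements of $\mathcal Y$ are conjugate under $\Gamma$. Conversely, $A$ with this form and flag is isometric to $W$ with its flag, so $\mathcal Y$ is nonempty. An element of $\Gamma$ that commutes with $Y$ preserves the line spanned by the cyclic vector $e_1$. It is therefore a scalar, and so is $\pm1$.
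\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A.~Alsetri and X.~Shao, \emph{Burgess-type character sum estimates over generalized arithmetic progressions of rank $2$}, arXiv:2509.07765.

\bibitem{An} N.~Andersen, \emph{Classification of congruences for mock theta functions and weakly holomorphic modular forms}, arXiv:1307.0169.

\bibitem{Bh1} M.~Bhargava, \emph{Higher composition laws III: The parametrization of quartic rings}, Ann. of Math. (2) \textbf{159} (2004), 1329--1360.

\bibitem{Bh2} M.~Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. (2) \textbf{162} (2005), 1031--1063.

\bibitem{Bh3} M.~Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem{BH} M.~Bhargava and P.~Harron, \emph{The equidistribution of lattice shapes of rings of integers in cubic, quartic, and quintic number fields}, Compos. Math. \textbf{152} (2016), 1111--1120.

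\bibitem{BV} M.~Bhargava and I.~Varma, \emph{On the mean number of $2$-torsion elements in the class groups, narrow class groups, and ideal groups of cubic orders and fields}, Duke Math. J. \textbf{164} (2015), 1911--1933.

\bibitem{Br} J.~H.~Bruinier, \emph{Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms}, Duke Math. J. \textbf{98} (1999), 595--611.

\bibitem{Bu} D.~A.~Burgess, \emph{On character sums and $L$-series}, Proc. London Math. Soc. (3) \textbf{12} (1962), 193--206.

\bibitem{CKKPPY} H.-J.~Chung, D.~Kim, M.~Kim, G.~Pappas, J.~Park and H.~Yoo, \emph{Abelian arithmetic Chern--Simons theory and arithmetic linking numbers}, arXiv:1706.03336.

\bibitem{DR} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, in Modular functions of one variable II, Lecture Notes in Math. \textbf{349}, Springer, 1973, 143--316.

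\bibitem{DV} D.~S.~Dummit and J.~Voight, with an appendix with R.~Foote, \emph{The $2$-Selmer group of a number field and heuristics for narrow class groups and signature ranks of units}, Proc. London Math. Soc. (3) \textbf{117} (2018), 682--726.

\bibitem{FK} \'E.~Fouvry and J.~Kl\"uners, \emph{On the negative Pell equation}, Ann. of Math. (2) \textbf{172} (2010), 2035--2104.

\bibitem{FIMR} J.~B.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.

\bibitem{Ha} P.~Hartung, \emph{Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory \textbf{6} (1974), 276--278.

\bibitem{He} E.~Hecke, \emph{Lectures on the theory of algebraic numbers}, Graduate Texts in Math. \textbf{77}, Springer, 1981.

\bibitem{HSV} W.~Ho, A.~Shankar and I.~Varma, \emph{Odd degree number fields with odd class number}, Duke Math. J. \textbf{167} (2018), 995--1047.

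\bibitem{LP} S.~Leslie and A.~Pollack, \emph{Modular forms of half-integral weight on exceptional groups}, Compos. Math. \textbf{160} (2024).

\bibitem{SW} W.~Sawin and M.~M.~Wood, \emph{Distributions of unramified extensions of global fields}, arXiv:2602.21032.

\bibitem{Sch} N.~R.~Scheithauer, \emph{The Weil representation of $\SL_2(\Z)$ and some applications}, Int. Math. Res. Not. (2009), 1488--1545.

\bibitem{Si} A.~Siad, \emph{Monogenic fields with odd class number Part II: even degree}, arXiv:2011.08842.

\bibitem{Wi} A.~Wiles, \emph{On class groups of imaginary quadratic fields}, J. London Math. Soc. (2) \textbf{92} (2015), 411--426.

\bibitem{Wo1} M.~M.~Wood, \emph{Rings and ideals parameterized by binary $n$-ic forms}, J. London Math. Soc. (2) \textbf{83} (2011), 208--231.

\bibitem{Wo2} M.~M.~Wood, \emph{Parametrization of ideal classes in rings associated to binary forms}, J. Reine Angew. Math. \textbf{689} (2014), 169--199.

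\end{thebibliography}

\end{document}
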